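\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\ba}{{\boldsymbol a}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\title{Total variation stability of high order difference schemes:\\
a nonlinear version of Thom\'ee's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider dissipative conservative difference schemes of order at least two, without limiters, for a genuinely nonlinear scalar conservation law in one space dimension. We prove that, near a constant state, the total variation is bounded uniformly in time and across shocks if and only if the iterated convolutions of the linearized scheme are bounded in $\ell^1$, that is, if and only if the order is odd. Such schemes also regularize bounded data into $BV$ at the Lax--Oleinik rate. No monotonicity and no discrete entropy inequality are assumed.
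\end{abstract}

\section{Introduction}

A linear difference scheme for the transport equation produces the sequences
$$
u^n=\ba^{\star n}\star u^0 ,
$$
where $\ba^{\star n}$ is the $n$-th convolution power of a finitely supported sequence $\ba$. In $n$ steps, the maximum norm and the total variation can be amplified by exactly the factor $\|\ba^{\star n}\|_{\ell^1}$. By Godunov's theorem \cite{Godunov}, a scheme of order at least two, other than a shift, has a negative coefficient and thus creates oscillations. Thom\'ee \cite{Thomee} showed that the amplification factor of a dissipative scheme is nevertheless bounded when the order is odd, and only then. The Gaussian bounds and local limit theorems of \cite{DSC,RSC,CF1,CF2,ARV} describe $\ba^{\star n}$ in great detail. In particular, Coulombel and Faye \cite{CF2} expand it to any order with a sharp remainder. Consequences for transport schemes with $BV$ data are drawn by Despr\'es \cite{Despres}.

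These schemes are built for the nonlinear equation
\begin{equation}\label{CL}
\partial_t u+\partial_x f(u)=0 ,
\end{equation}
and one would like to know whether linear stability still controls them once shocks have formed. Strang's theorem \cite{Strang} passes from linear stability to nonlinear convergence, but only for smooth solutions. The theory of discrete shock profiles, see e.g. \cite{MR,Michelson}, deals with perturbations of one travelling wave. For general data, total variation bounds are known for monotone schemes \cite{CM}, which are of first order, and for schemes whose oscillations are suppressed by limiters \cite{Harten,Shu}. Convergence at high order is otherwise obtained by building entropy inequalities into the method, see \cite{WS} for a recent instance, or by assuming a uniform bound, as in Tadmor's study of vanishing hyperviscosity \cite{Tadmor}. We know of no published total variation bound, valid across shocks and for general data, for a high order scheme without limiters.

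In this article we show that, for a convex or concave flux, Thom\'ee's linear condition is necessary and sufficient for such a bound. The scheme is arbitrary: apart from smoothness, all assumptions on it concern its linearizations at \emph{constant} states. The data have small oscillation but arbitrarily large variation. For Runge--Kutta schemes with high order artificial dissipation, the smallness reduces to a CFL condition, so that all bounded data are covered.

\paragraph{Notation.} For a sequence $v$ indexed by $\Z$, we set $(Dv)_j:=v_j-v_{j-1}$, $\TV(v):=\|Dv\|_{\ell^1}$ and $\osc v:=\sup v-\inf v$. The number of elements of a finite interval $I\subset\Z$ is $|I|$, and $x_+:=\max(x,0)$.

\section{Assumptions and main result}

We consider the conservative scheme
\begin{equation}\label{scheme}
u^{n+1}=u^n-D\,\cF[u^n],\qquad \cF[u]_j:=\cF(u_{j-r+1},\dots,u_{j+r}).
\end{equation}
The ratio $\Delta t/\Delta x$ is included in the real valued function $\cF$, so \eqref{scheme} approximates \eqref{CL} with $f(s):=\cF(s,\dots,s)$ and $\Delta t=\Delta x$. We fix a state $\bar u\in\R$ and positive constants $\delta_0\le1/2$, $c_0$ and $C_0$.

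\begin{assumption}\label{A1}
The function $\cF$ is of class $C^2$ on $[\bar u-\delta_0,\bar u+\delta_0]^{2r}$, its first and second derivatives are bounded by $C_0$, and $|f''|\ge c_0$.
\end{assumption}

The linearization of \eqref{scheme} at a constant state $s$ is the convolution with a real sequence $\ba_s$ supported in $[-r,r]$. We let $F_s(\zeta):=\sum_i(\ba_s)_i\,\zeta^i$ be its symbol.

\begin{assumption}\label{A2}
There is an odd integer $p\ge3$ such that, for $|s-\bar u|\le\delta_0$ and $|\xi|\le\pi$,
$$
\big|F_s(\e^{\ii\xi})-\e^{\ii f'(s)\xi}\big|\le C_0\,\xi^{p+1},\qquad
\big|F_s(\e^{\ii\xi})\big|\le1-c_0\,\xi^{p+1}.
$$
\end{assumption}

This is the parabolic case of \cite{CF2} with a single tangency point. Our main result is the following.

\begin{theorem}\label{thm}
Let Assumptions \ref{A1} and \ref{A2} hold. There exist $\delta>0$ and $C>0$, depending only on $(r,p,\delta_0,c_0,C_0)$, with the following property. If $\|u^0-\bar u\|_{\ell^\infty}\le\delta$, then the solution to \eqref{scheme} is defined for all times, and for every $n\ge1$,
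\begin{equation}\label{mainTV}
\TV(u^n)\le C\,\TV(u^0).
\end{equation}
Moreover, whether $\TV(u^0)$ is finite or not, for every $s\in\R$ and every finite interval $I\subset\Z$,
\begin{align}
\|u^n-s\|_{\ell^\infty}&\le C\,\|u^0-s\|_{\ell^\infty},\label{mainsup}\\
\sum_{j\in I}|u^n_j-u^n_{j-1}|&\le C\Big(\frac{|I|}{n}+\osc u^0\Big).\label{mainloc}
\end{align}
\end{theorem}

Up to the constant $C$, these are the total variation bound, the maximum principle and the Lax--Oleinik smoothing effect of entropy solutions \cite{Lax}. Godunov's theorem rules out $C=1$. The estimates contain no logarithm and no growth in time, and they do not involve the mesh size. The scheme need not even be of order $p$ for the nonlinear equation.

Theorem \ref{thm} leads to the announced characterization.

\begin{corollary}\label{cor1}
Let Assumption \ref{A1} hold, and let $|F_{\bar u}(\e^{\ii\xi})|<1$ for $0<|\xi|\le\pi$. Let $p\ge2$ be an integer such that $F_s(\e^{\ii\xi})=\e^{\ii f'(s)\xi}+O(\xi^{p+1})$ for every $s$ near $\bar u$, the exponent being optimal for $s=\bar u$. The following are equivalent:
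\begin{enumerate}
\item[(i)] $p$ is odd;
\item[(ii)] the sequence $(\ba_{\bar u}^{\star n})_{n\ge1}$ is bounded in $\ell^1$;
\item[(iii)] for some $\delta,C>0$, all data with $\|u^0-\bar u\|_{\ell^\infty}\le\delta$ give global solutions satisfying \eqref{mainTV};
\item[(iv)] for some $\delta>0$ and every $u_0\in BV(\R)$ with $\|u_0-\bar u\|_{L^\infty}\le\delta$, the solutions starting from the cell averages of $u_0$ exist for $n\Delta x\le1$, and their total variation is bounded independently of $n$ and $\Delta x$.
\end{enumerate}
\end{corollary}

Convergence to the entropy solution, the large time asymptotics and large data are discussed in Section \ref{sec4}. We do not treat first order schemes or nonconvex fluxes, and the constants are not explicit, since one step uses compactness. For systems, total variation bounds can fail even for the Godunov scheme \cite{BBJ}.

Let us describe the proof. A shock of strength $\ell^{-p}$ spreads over about $\ell$ cells. At that scale, \eqref{scheme} behaves like a Burgers equation with dissipation of order $p+1$, which has no comparison principle. We do not try to describe these layers. We work instead with a primitive $U$ of $u$, and show that $u$ is regular wherever the graph of $U$ is almost touched from below by a straight segment (Proposition \ref{P2}). This forces $U$ to be almost concave, and each layer to carry a net decrease of $u$ that pays for its oscillations (Proposition \ref{P3}). It also yields a Hopf--Lax formula, hence the bound on the amplitude. In the regions where the waves are too weak to be nonlinear, the generalized Gaussian bounds take over.

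Several ideas are borrowed. Passing to the primitive in order to exploit a single entropy is the method of De Lellis, Otto and Westdickenberg \cite{DOW}, made quantitative by Lamy and Otto \cite{LO}. The positive quantity \eqref{quartic} below is the one found in compensated compactness \cite{Tartar}. That contact from below alone determines the solutions to convex Hamilton--Jacobi equations is due to Barron and Jensen \cite{BJ}. Our use of the convex envelope is that of the Alexandrov--Bakelman--Pucci estimate, and the rescaling and point selection arguments are of a standard type.

\section{Proof of Theorem \ref{thm}}

\subsection{Fixing the notation}

Replacing $u$ by $\pm(u-\bar u)$, we assume that $\bar u=0$ and $f''\ge c_0$. We extend $f$ to $\R$ with $c_0\le f''\le C$, and we write $m:=p+1=2\mu$. Positive constants $C,c$ may change from line to line and depend only on $(r,p,\delta_0,c_0,C_0)$. Any further dependence is indicated.

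Until Paragraph \ref{end}, we consider a solution $(u^n)_{0\le n\le T}$ and a constant state $s$ such that
\begin{equation}\label{apriori}
|u^n_j|\le\delta\quad(j\in\Z,\ 0\le n\le T),\qquad |s|\le\delta,
\end{equation}
where $\delta\le\delta_0$. All times lie in $[0,T]$, and no constant depends on $T$ or $s$.

Choose $U^0$ with $DU^0=u^0$ and set $U^{n+1}:=U^n-\cF[u^n]$, so that $DU^n=u^n$. We write
$$
\ba=(a_i):=\ba_s,\qquad\alpha:=f'(s),\qquad w:=u-s,\qquad W^n_j:=U^n_j-sj+f(s)\,n .
$$
We are free to add a constant to $W$. If $Q^n$ is the remainder in the first order Taylor expansion of $\cF[u^n]$ at the state $s$, then
\begin{equation}\label{eqW}
DW^n=w^n,\qquad W^{n+1}=\ba\star W^n-Q^n,\qquad w^{n+1}=\ba\star w^n-DQ^n .
\end{equation}
With $v^\sharp_j:=\max_{|i-j|\le r}|v_i|$ and $f_s(w):=f(s+w)-f(s)-f'(s)w$, Assumption \ref{A1} gives the pointwise bounds
\begin{gather}
|Q|\le C(w^\sharp)^2,\qquad |DQ|+|Q-f_s(w)|\le C\,w^\sharp\,(Dw)^\sharp,\label{Q}\\
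|W^{n+1}-W^n|+|w^{n+1}|\le C\,(w^n)^\sharp.\label{onestep}
\end{gather}
Assumption \ref{A2} gives $\sum_i a_i=1$ and, for some $\beta\in[c_0,C]$,
\begin{equation}\label{moments}
\sum_i a_i(i-\alpha)^k=0\quad(1\le k\le p),\qquad \frac1{m!}\sum_i a_i(i-\alpha)^m=-(-1)^\mu\beta .
\end{equation}
For lattice points $z=(j,n)$ and $z_0=(j_0,n_0)$, we use the distance and the backward cylinders
$$
\dist(z,z_0):=\max\big(|j-j_0-\alpha(n-n_0)|,\,|n-n_0|^{1/m}\big),\qquad
\cC_h(z_0):=\{z:\ n\le n_0,\ \dist(z,z_0)\le h\}.
$$

\subsection{Gaussian bounds and local regularity}

Let $S(x,t):=(|x|^m/t)^{1/p}$ for $t>0$. This function is convex and homogeneous of degree one, hence subadditive. Bounds of the following type are known \cite{DSC,CF1,CF2}. We recall the contour argument because we need uniform constants.

\begin{lemma}\label{L1}
For $0\le k\le m+1$, $n\ge0$ and $j\in\Z$,
$$
|(D^k\ba^{\star n})_j|\le C_1(1+n)^{-(k+1)/m}\,\e^{-c_1S(j-\alpha n,1+n)} .
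$$
\end{lemma}

\begin{proof}
Let $P(\zeta):=\e^{-\ii\alpha\zeta}F_s(\e^{\ii\zeta})$ and $\zeta=\xi-\ii\lambda$, with $|\xi|\le\pi$ and $|\lambda|\le1$. By \eqref{moments}, $|P'(\zeta)|\le C|\zeta|^p$. Assumption \ref{A2} and Young's inequality then give $|P(\zeta)|\le\exp(-c\xi^m+C\lambda^m)$. Shifting the contour in the Fourier inversion formula, we get, with $x=j-\alpha n$,
$$
|(D^k\ba^{\star n})_j|\le C\e^{-x\lambda+Cn\lambda^m}\int_{-\pi}^\pi(|\xi|+|\lambda|)^k\,\e^{-cn\xi^m}\,{\rm d}\xi .
$$
The left hand side vanishes unless $|x|\le C(1+n)$. We may thus take $\lambda=\theta\,{\rm sgn}(x)\,(|x|/(1+n))^{1/p}$ with a small constant $\theta>0$, which gives the result.
\end{proof}

The Gaussian bound survives the addition of a drift with linear growth.

\begin{lemma}\label{L2}
There is $\eps_0>0$ with the following property. Let $b:\R\to(0,\infty)$ be $\eta$-Lipschitz, with $\eta T\le\eps_0$. Let $v^{n+1}=\ba\star v^n+Dg^n$ for $0\le n<T$, where $|g^n_j|\le b(j-\alpha n)\,(v^n)^\sharp_j$. Then, for $n\le T$,
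$$
|v^n_j|\le C\exp\big(Cn\,b(j-\alpha n)^{m/p}\big)\,\Gamma^n_j,\qquad
\Gamma^n_j:=\sum_i\frac{\e^{-\frac{c_1}8S(j-i-\alpha n,1+n)}}{(1+n)^{1/m}}\,|v^0_i| .
$$
\end{lemma}

\begin{proof}
Let $\phi^n_j:=\gamma n\,b(j-\alpha n)^{m/p}$ with $\gamma$ large. We prove $|v|\le2C_1\e^{\phi}\Gamma$ by induction on $n$. Fix $(j,n)$ and write $b=b(j-\alpha n)$, $\tau=n-n'$ and $x=j-i-\alpha\tau$. Duhamel's formula and Lemma \ref{L1} give
\begin{equation}\label{duhamel}
|v^n_j|\le C_1\Gamma^n_j+C\sum_{n'<n}\sum_i\tau^{-2/m}\,\e^{-\frac{c_1}2S(x,\tau)}\big(b+\eta(1+|x|)\big)\,|v^{n'}_i| .
\end{equation}
By subadditivity, $\Gamma^{n'}_i\le\big(\frac{1+n}{1+n'}\big)^{1/m}\e^{\frac{c_1}8S(x,\tau)}\,\Gamma^n_j$. By Young's inequality,
$$
\phi^{n'}_i-\phi^n_j\le-\gamma\tau b^{m/p}+C\gamma T\big(b^{1/p}\eta|x|+(\eta|x|)^{m/p}\big)
\le-\gamma\tau b^{m/p}+C\gamma\eps_0\big(\tau b^{m/p}+S(x,\tau)\big).
$$
If $\gamma\eps_0$ is small, the last term in \eqref{duhamel} is therefore at most $2C_1\e^{\phi^n_j}\Gamma^n_j$ times
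$$
C\sum_{n'<n}\Big(\frac{1+n}{1+n'}\Big)^{1/m}\Big(b\,\tau^{-1/m}\e^{-\gamma\tau b^{m/p}/2}+\eta\Big)\le C(\gamma^{-p/m}+\eps_0).
$$
Here we compared the sum with an integral for $n'\ge n/2$, and used $b\,\e^{-\gamma\tau b^{m/p}/2}\le C(\gamma\tau)^{-p/m}$ for $n'<n/2$. Choosing $\gamma$ and then $\eps_0$ makes this factor less than $1/2$.
\end{proof}

We shall twice use the following identity. Let $\Phi^n_j$ be nondecreasing in $j$, equal to $0$ for $j$ near $-\infty$ and to $1$ for $j$ near $+\infty$. Set $\varphi^n_j:=\Phi^n_{j+1}-\Phi^n_j$ and $\langle W\rangle^n:=\sum_j\varphi^n_jW^n_j$. Summation by parts in \eqref{eqW} gives
\begin{equation}\label{average}
\langle W\rangle^{n+1}-\langle W\rangle^n=-\sum_jR^n_jw^n_j-\sum_j\varphi^{n+1}_jQ^n_j,\qquad
R^n_j:=\sum_ia_i\Phi^{n+1}_{j+i}-\Phi^n_j .
\end{equation}

\begin{lemma}\label{L3}
There is a constant $h_0\ge1$ such that the following hold.
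\begin{enumerate}
\item[(a)] If $0<h^m\le n_0$ and $|w|\le h^{-p}$ on $\cC_h(z_0)$, then $|u^{n_0}_{j_0\pm1}-u^{n_0}_{j_0}|\le Ch^{-m}$.
\item[(b)] Let $h\ge h_0$ and $n_2-n_1\le2h^m$. If $|w|\le M\le h^{-p}$ on a box $\{n_1\le n\le n_2,\ |j-x_0-\alpha n|\le h\}$, then the oscillation of $W$ on this box is at most $CMh$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The bound is trivial for bounded $h$, so we take $h$ large. It suffices to estimate $Dw(z_0)$, since the other difference follows by shifting $z_0$ and halving $h$. Let $\chi$ be smooth, equal to $1$ on $[-\frac14,\frac14]^2$ and supported in $[-\frac12,\frac12]^2$. Set
$$
\chi^n_j:=\chi\Big(\frac{j-j_0-\alpha(n-n_0)}h,\frac{n-n_0}{h^m}\Big),\qquad G^n_j:=(D\ba^{\star(n_0-n)})_{j_0-j} .
$$
Since $G^n_j=\sum_ia_iG^{n+1}_{j+i}$, testing the equation for $w$ with $\chi G$ gives
$$
Dw(z_0)=\sum_{n<n_0}\sum_j\Big(E^n_jw^n_j-(\chi G)^{n+1}_j(DQ^n)_j\Big),\qquad
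E^n_j:=\sum_ia_i(\chi^{n+1}_{j+i}-\chi^n_j)\,G^{n+1}_{j+i}.
$$
The support of $E$ is at distance at least $h/5$ from $z_0$. There $|D^kG|\le Ch^{-k-2}$ for $k\le m$, by Lemma \ref{L1}. Expand
$$
\chi^{n+1}_{j+i}-\chi^n_j=\sum_{k=1}^p\chi_k\,(i-\alpha)^k+O(h^{-m}),\qquad\chi_k=O(h^{-k}).
$$
In the $k$-th term, write $G^{n+1}_{j+i}$ as a polynomial in $i$ of degree at most $p-k$, plus $O(h^{k-m-2})$. The polynomial parts cancel by \eqref{moments}, so $|E|\le Ch^{-m-2}$. The first sum is thus at most $Ch^{m+1}h^{-m-2}h^{-p}=Ch^{-m}$. After summation by parts, the second sum is at most
$$
Ch^{-2p}\sum_{1\le\tau\le h^m}\big(\tau^{-2/m}+h^{-1}\tau^{-1/m}\big)\le Ch^{m-2-2p}=Ch^{-m}.
$$

(b) Use \eqref{average} with $\Phi^n_j=\Phi((j-x_0-\alpha n)/h)$, where $\Phi$ is smooth and $\Phi'$ is supported in $[-\frac12,\frac12]$. By \eqref{moments}, $|R|\le Ch^{-m}$. Hence $\langle W\rangle^n$ changes by at most $C(Mh^{-p}+M^2)$ in one step, and by at most $CMh$ in all. On the box, $|W^n_j-\langle W\rangle^n|\le2Mh$.
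\end{proof}

\subsection{A gradient estimate for the primitive}

This paragraph shows that a lower bound on $W$ controls $w$. It is essential that $\eps$ below can be arbitrarily small.

\begin{proposition}\label{P1}
For every $\eps\in(0,1]$ there exist $K_\eps\ge1$ and $\delta_\eps>0$ such that the following holds for $\delta\le\delta_\eps$. Let $0<h^m\le n_0$ and $\kappa\ge0$, and define $\ell$ by
\begin{equation}\label{defl}
\ell^{1-p}=\eps\kappa+K_\eps h^{1-p}.
\end{equation}
If $W\ge W(z_0)-\kappa$ on $\cC_h(z_0)$, then $|w|\le\ell^{-p}$ on $\cC_\ell(z_0)$.
\end{proposition}

We argue by induction on the scale. Given a large parameter $\Lambda$, we say that $\mathsf P(\ell)$ holds at a point if, at this point,
$$
|w|^{1-1/p}\le\max\big(\ell^{1-p},\,W/\Lambda\big).
$$

\begin{lemma}\label{L4}
There is $\Lambda_0$ such that the following holds for $\Lambda,\ell\ge\Lambda_0$. Let $z=(j,n)$ with $\ell^m\le n\le n_0$. Let $B_h$ be the set of points with time at most $n_0$ and at distance at most $h$ from $z$. If $\mathsf P(\ell)$ holds on $B_\ell$ and $W(z)\le3\Lambda\ell^{1-p}$, then $|w|\le(\ell/2)^{-p}$ on $B_{\ell/2}$.
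\end{lemma}

\begin{proof}
Let $Z:=\max(\Lambda\ell^{1-p},W)$. At a point of $B_\ell$ where $Z\le4\Lambda\ell^{1-p}$, we have $|w|\le8\ell^{-p}\le(\ell/2)^{-p}$. It thus suffices to prove $Z\le\frac72\Lambda\ell^{1-p}$ on $B_{\ell/2}$. Suppose that this fails, and let $h\in[1,\ell/2]$ be the least distance from $z$ at which it fails.

Since $|w|\le1$, we have $|w|\le Z/\Lambda$ on $B_\ell$. By \eqref{onestep}, a unit step in $j$ or in $n$ within $B_{3\ell/4}$ changes $Z$ by a factor $1+O(1/\Lambda)$. For large $\Lambda$, this first shows that $h\ge h_0$. Next, every point of $B_h$ is a bounded number of steps away from a point of $B_h$ at distance less than $h$ from $z$. Hence $Z\le4\Lambda\ell^{1-p}$ on $B_h$. By Lemma \ref{L3}(b), $W\le(3\Lambda+C)\ell^{1-p}$ on $B_h$, which is a contradiction for large $\Lambda$.
\end{proof}

\begin{lemma}\label{L5}
There is $\Lambda_1\ge\Lambda_0$ such that, for every $\Lambda\ge\Lambda_1$, there is $\ell_\Lambda\ge\Lambda_0$ with the following property. Let $K:=2\Lambda^3$, $\ell\ge\ell_\Lambda$ and $(K\ell)^m\le n_0$. If $W\ge0$ and $\mathsf P(\ell)$ hold on $\cC_{K\ell}(z_0)$, then $\mathsf P(2\ell)$ holds at $z_0$.
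\end{lemma}

\begin{proof}
In this proof, $C$ and $c$ do not depend on $\Lambda$. Fix a large $\Lambda$ and suppose that there are counterexamples with $\ell\to\infty$. The scheme, the solution and the state $s$ may vary along the sequence. Since $\mathsf P(\ell)$ holds at $z_0$ and $\mathsf P(2\ell)$ fails there, we have $W(z_0)\le\Lambda\ell^{1-p}$ and $|w(z_0)|\ge(2\ell)^{-p}$.

\emph{Step 1: the limit equation.} We regard $\ell^{p-1}W$ and $\ell^pw$ as functions of
$$
x=\frac{j-j_0-\alpha(n-n_0)}\ell,\qquad t=\frac{n-n_0}{\ell^m},\qquad
(x,t)\in\mathcal R:=[-\Lambda^3-1,\Lambda^3+1]\times[-\Lambda^5-1,0].
$$
By Lemmas \ref{L4} and \ref{L3}(b), $\min(\ell^{p-1}W,3\Lambda)$ is $C$-Lipschitz for the distance $\max(|x|,|t|^{1/m})$. Along a subsequence, it converges uniformly to a function $V\ge0$ on $\mathcal R$ with the same property.

Where $\ell^{p-1}W\le3\Lambda$, Lemmas \ref{L4} and \ref{L3}(a) give $\ell^p|w|+\ell^m|Dw|\le C$. Thus $\ell^pw$ differs by $O(\theta)$ from the difference quotient of $\ell^{p-1}W$ with step $\theta$ in $x$. It follows that, on $\Omega:=\{V<3\Lambda\}$, $\ell^pw$ converges locally uniformly to $v:=\partial_xV$. The function $v$ is bounded, Lipschitz in $x$ and H\"older continuous in $t$, and
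$$
V(0,0)\le\Lambda,\qquad|v(0,0)|\ge2^{-p}.
$$
We may also assume that $\beta$ converges, and that $\ell^{2p}f_s(\ell^{-p}\,\cdot)$ converges in $C^1_{\rm loc}$ to a function $g\in C^{1,1}$ with $g(0)=g'(0)=0$ and $c_0\le g''\le C$. By \eqref{Q}, $\ell^{2p}Q\to g(v)$ locally uniformly in $\Omega$. Testing \eqref{eqW} with a smooth function of $(x,t)$ and using \eqref{moments}, we obtain in the interior of $\Omega$
\begin{equation}\label{limit}
\partial_tV+g(v)+(-1)^\mu\beta\,\partial_x^mV=0 .
\end{equation}

For large $\Lambda$, $\Omega$ contains all points of $\mathcal R$ within distance $1$ of $\{V\le2\Lambda\}$. We now use the interior Schauder estimate \cite{Eidelman}: if $\phi$ is bounded and $(\partial_t+(-1)^\mu\beta\partial_x^m)\phi$ is H\"older continuous on a backward cylinder, then $\partial_t\phi$ and $\partial_x^k\phi$, $k\le m$, are H\"older continuous on smaller cylinders, with the corresponding bounds. We apply it first to $V$ minus its value at the center, and then to $v$. We find that $v$ is a classical solution of the $x$-derivative of \eqref{limit}, with $|\partial_x^kv|\le C$ for $k\le m$, near all points where $V\le2\Lambda$, $|x|\le\Lambda^3$ and $-\Lambda^5\le t<0$.

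\emph{Step 2: an energy weighted by the primitive.} Let $q:=\mu+17$ and
$$
\rho:=\Big(1-\frac V{2\Lambda}-\frac{x^2}{\Lambda^6}\Big)_+\in[0,1],\qquad
E(t):=\frac12\int\rho^qv^2\,{\rm d}x,\qquad G(v):=\int_0^vy\,g'(y)\,{\rm d}y .
$$
Where $\rho>0$, we have $\partial_t\rho=(g(v)+(-1)^\mu\beta\,\partial_x^pv)/(2\Lambda)$ and $\partial_x\rho=-v/(2\Lambda)-2x/\Lambda^6$. Integration by parts gives
\begin{multline}\label{energy}
E'=-\frac q{2\Lambda}\int\rho^{q-1}\Big(vG(v)-\frac{v^2}2g(v)\Big)-\beta\int\rho^q|\partial_x^\mu v|^2\\
-\frac{2q}{\Lambda^6}\int x\,\rho^{q-1}G(v)-\beta\int B\,\partial_x^\mu v ,
\end{multline}
with $B:=\partial_x^\mu(\rho^qv)-\rho^q\partial_x^\mu v+\frac q{4\Lambda}\partial_x^{\mu-1}(\rho^{q-1}v^2)$. The first two terms are dissipative, because
\begin{equation}\label{quartic}
vG(v)-\frac{v^2}2g(v)=\frac v2\int_0^vy(v-y)\,g''(y)\,{\rm d}y\ge\frac{c_0}{12}v^4 .
\end{equation}
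We show that they absorb the other two, up to $O(\Lambda^{-6})$. All integrals are over $|x|\le\Lambda^3$. For any $\theta>0$, the integrand of the third term is at most
$$
C\Lambda^{-3}\rho^{q-1}|v|^3\le\theta\Lambda^{-1}\rho^{q-1}v^4+C_\theta\Lambda^{-9},
$$
which is what we need.

For the fourth term, let $N:=\sum_{k<\mu}|\partial_x^kv|\le C$. Where $\rho>0$, we have $|\partial_x^k\rho|\le C\Lambda^{-1}(N+\Lambda^{-2})$ for $1\le k\le\mu$. Therefore
$$
|B|\le C\Lambda^{-1}(\rho+\Lambda^{-1})^{q-1}(N^2+\Lambda^{-4}).
$$
The region $\rho\le\Lambda^{-1/2}$ contributes at most $C\Lambda^{2-(q-1)/2}\le C\Lambda^{-6}$. In the region $\rho\ge\Lambda^{-1/2}$,
$$
|B\,\partial_x^\mu v|\le\tfrac12\rho^q|\partial_x^\mu v|^2+C\Lambda^{-2}\rho^{q-2}N^4+C\Lambda^{-10}.
$$
At a point $x$ of this region, $\rho$ stays within a factor $2$ of $\rho(x)$ on $[x-1,x+1]$. The Sobolev inequality and the bound on $\partial_x^\mu v$ give $N(x)^4\le C\int_{x-1}^{x+1}(v^4+|\partial_x^\mu v|^2)$. Hence
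$$
\Lambda^{-2}\int_{\rho\ge\Lambda^{-1/2}}\rho^{q-2}N^4\le C\Lambda^{-3/2}\int\rho^{q-1}v^4+C\Lambda^{-1}\int\rho^q|\partial_x^\mu v|^2 ,
$$
and this is absorbed when $\Lambda$ is large.

\emph{Step 3: conclusion.} By Step 2 and the Cauchy--Schwarz inequality, on $(-\Lambda^5,0)$,
$$
E'\le-c\Lambda^{-1}\int\rho^{q-1}v^4+C\Lambda^{-6}\le-c\Lambda^{-4}E^2+C\Lambda^{-6}.
$$
Comparison with a large multiple of $\Lambda^4/(t+\Lambda^5)$ and continuity at $t=0$ give $E(0)\le C/\Lambda$. On the other hand, $\rho(0,0)\ge1/2$, $|v(0,0)|\ge2^{-p}$, and both functions are $C$-Lipschitz in $x$ near the origin. So $E(0)\ge c$, which is a contradiction for large $\Lambda$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
Normalize $W(z_0)=\kappa$, so that $W\ge0$ on $\cC_h(z_0)$. Take $\Lambda:=\max(\Lambda_1,2^{p-1}/\eps)$, $K:=2\Lambda^3$ and $2\delta_\eps\le(2\ell_\Lambda)^{-p}$. We claim that $\mathsf P(\lambda)$ holds on $\cC_{h-K\lambda}(z_0)$ for every $\lambda\in(0,h/K]$. This is clear for $\lambda\le2\ell_\Lambda$, since $|w|\le2\delta$. For $\lambda\ge\ell_\Lambda$, Lemma \ref{L5} shows that the claim for $\lambda$ implies the claim for $2\lambda$. So it holds for every $\lambda$.

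Take $K_\eps:=(2K+2)^{p-1}$ and $\lambda:=2\ell$. Then $(K+1)\lambda\le h$, so $\mathsf P(\lambda)$ holds on $\cC_\lambda(z_0)$. Moreover, $W(z_0)\le\ell^{1-p}/\eps\le\Lambda\lambda^{1-p}$. If $\lambda\ge\ell_\Lambda$, we conclude by Lemma \ref{L4}. Otherwise, we conclude by $|w|\le2\delta$.
\end{proof}

\subsection{Contact from below at a single time}

We now show that the lower bound in Proposition \ref{P1} is only needed at time $n_0$. The reason is that, by convexity of $f$, the function $W$ is almost nonincreasing along lines of speed $\alpha$, even when they cross shocks.

\begin{lemma}\label{L6}
There is $h_1\ge h_0$ such that the following holds for small $\delta$. Let $h\ge h_1$, and let $|w^{n_1}_j|\le h^{-p}$ for $|j-j_1|\le h$. Then for every $n_2\ge n_1$ there is $j_2$ with
$$
|j_2-j_1-\alpha(n_2-n_1)|\le h,\qquad W^{n_2}_{j_2}\le W^{n_1}_{j_1}+Ch^{1-p}.
$$
\end{lemma}

\begin{proof}
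For $n_1\le n\le n_2$, let $x:=j-j_1-\alpha(n-n_1)$ and
$$
h_n^m:=(h/2)^m+\min(n-n_1,n_2-n),\qquad\zeta^n_j:=(1-x^2/h_n^2)_+,\qquad\omega^n_j:=h_n^{-1}(\zeta^n_j)^{2m}.
$$
Set $e_n:=\sum_j\omega^n_j(w^n_j)^2$. We use \eqref{average} with $\Phi^n_j=\Phi(x/h_n)$, where $\Phi'(y)$ is a multiple of $(1-y^2)_+^{2m}$.

If $h$ is large in terms of $L$, moving $(j,n)$ by at most $L$ steps changes $\zeta$ by at most $C_L/h_n$. The values $\omega,\omega'$ of the weight at two such points thus satisfy
\begin{equation}\label{weights}
\omega'\le C\omega+C_Lh_n^{-2m-1},
\end{equation}
with $C$ independent of $L$. The same comparison holds in both directions between $\varphi^{n+1}_j$ and $\omega^n_j$. All sums below have $O(h_n)$ terms and $|w|\le1$, so the last term of \eqref{weights} always contributes at most $C_Lh_n^{-2p}$.

By \eqref{moments} and $|h_{n+1}/h_n-1|\le Ch_n^{-m}$, we have $|R^n_j|\le Ch_n^{-m}(\zeta^n_j+1/h_n)^m$. Young's inequality gives, for any $\theta\in(0,1)$,
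$$
\sum_j|R^n_jw^n_j|\le\theta e_n+C_\theta h_n^{-2p}.
$$
Since $w^\sharp\le|w|+r(Dw)^\sharp$, \eqref{Q} gives $Q\ge\frac{c_0}4w^2-C((Dw)^\sharp)^2$. Therefore
\begin{equation}\label{sub}
\langle W\rangle^{n+1}-\langle W\rangle^n\le(\theta-c)\,e_n+C\sum_j\omega^n_j|Dw^n_j|^2+C_\theta h_n^{-2p}.
\end{equation}

To control the sum, we linearize $L$ steps of the scheme. This gives $|Dw^n|\le k\star|w^{n-L}|$, where $k\ge0$ is supported in $[-rL-1,rL+1]$ and, by Lemma \ref{L1},
$$
\|k\|_{\ell^1}\le\|D\ba^{\star L}\|_{\ell^1}+C_L\delta\le CL^{-1/m}+C_L\delta .
$$
Choose $L$ and then $\delta$ so that $\|k\|_{\ell^1}\le\theta$. For $n\ge n_1+L$, the Cauchy--Schwarz inequality and \eqref{weights} bound the sum in \eqref{sub} by $C\theta^2e_{n-L}+C_Lh_n^{-2p}$. For $n<n_1+L$, the hypothesis and \eqref{onestep} bound it by $C_Lh^{-2p}$.

We fix $\theta$ small and sum \eqref{sub} over $n$. The terms containing $e_n$ have a nonpositive sum. Since $2p>m$, we get
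$$
\langle W\rangle^{n_2}-\langle W\rangle^{n_1}\le C\sum_nh_n^{-2p}\le Ch^{m-2p}=Ch^{1-p}.
$$
Finally, $\langle W\rangle^{n_1}\le W^{n_1}_{j_1}+h^{1-p}$, and $\langle W\rangle^{n_2}$ is an average over admissible indices $j_2$.
\end{proof}

\begin{proposition}\label{P2}
For every $\eps\in(0,1]$ there exist $K_\eps\ge1$ and $\delta_\eps>0$ such that the following holds for $\delta\le\delta_\eps$. Let $0<h^m\le n_0$, and assume only that
$$
W^{n_0}_j\ge W^{n_0}_{j_0}-\kappa\qquad\text{for }|j-j_0|\le h .
$$
Then, with $\ell$ given by \eqref{defl}, we have $|w|\le\ell^{-p}$ on $\cC_\ell(z_0)$ and $|u^{n_0}_{j_0\pm1}-u^{n_0}_{j_0}|\le C\ell^{-m}$. The constant $C$ does not depend on $\eps$.
\end{proposition}

\begin{proof}
The second bound follows from the first by Lemma \ref{L3}(a). We may assume $h\ge2h_1$, since otherwise $\ell\le1$ for large $K_\eps$. We also take $2\delta\le h_1^{-p}$ and normalize $W(z_0)=\kappa$. It suffices to prove that $W\ge-Ch^{1-p}$ on $\cC_{h/4}(z_0)$. Proposition \ref{P1} then applies on this cylinder and gives the result, with a larger $K_\eps$.

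Let $d(z):=h/2-\dist(z,z_0)$, and let $B$ be the maximum of $-W\,d^{\,p-1}$ on $\cC_{h/2}(z_0)$. We must bound $B$, so assume $B\ge2^p$. Let $z$ be a maximum point, $d:=d(z)>0$, $\theta:=B^{-1/p}$ and $h':=\theta d$. On $\cC_{h'}(z)$,
$$
W\ge-B\big((1-\theta)d\big)^{1-p}\ge W(z)-CB\theta\,d^{1-p}=W(z)-C(h')^{1-p}.
$$
Proposition \ref{P1} with $\eps=1$ gives $|w|\le\lambda^{-p}$ on $\cC_\lambda(z)$, for some $\lambda\in[ch',h']$. We apply Lemma \ref{L6} from $z$ up to time $n_0$, at the scale $\max(\lambda,h_1)\le h/2$. It provides $j_2$ with $|j_2-j_0|\le h$ and
$$
0\le W^{n_0}_{j_2}\le W(z)+C(h')^{1-p}=\big(-B+CB^{1-1/p}\big)\,d^{1-p}.
$$
Hence $B\le C$.
\end{proof}

From now on, $K_\eps$ and $\delta_\eps$ are the constants of Proposition \ref{P2}.

\subsection{The local bound on the variation}

The next result is deduced from Proposition \ref{P2} at a fixed time, without further use of the scheme.

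\begin{proposition}\label{P3}
Let $\delta$ be small, $n\ge1$, $R\ge n^{1/m}$, $x_*\in\R$ and $\omega_j:=\e^{-|j-x_*|/R}$. Then
$$
\sum_j\omega_j|Du^n_j|\le C\Big(\frac Rn+\frac1R\sum_j\omega_j|u^n_j-s|\Big).
$$
\end{proposition}

\begin{proof}
We drop the index $n$ and set $H:=n^{1/m}$. The estimate is trivial for $H\le120$, so we assume $H>120$. Let $\eps$ be small and $A:=K_\eps/\eps$. Until the last line of the proof, constants do not depend on $\eps$.

Let $d(j)$ be the largest integer $h\le H$ for which there is $s'\in[-\delta,\delta]$ with
$$
\operatorname*{osc}_{|i-j|\le h}\,(U_i-s'i)\le Ah^{1-p}.
$$
The function $d$ is $1$-Lipschitz, and $d\ge120$ for small $\delta$. Proposition \ref{P2} gives
\begin{equation}\label{Dud}
|u_{j\pm1}-u_j|\le C\ell(j)^{-m},\qquad\text{where}\quad\ell(j)^{1-p}:=\eps A\,d(j)^{1-p}.
\end{equation}
It is thus enough to estimate the finite quantity $\Sigma:=\sum_j\omega_j\,d(j)^{-m}$.

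\emph{Step 1: $U$ is almost concave.} Let $I$ be an interval of $\Z$ contained in $[j-d(j)/2,j+d(j)/2]$. Let $U_I$ be the affine function that agrees with $U$ at the endpoints of $I$. We claim that
\begin{equation}\label{concave}
U\ge U_I-C\eps A\,d(j)^{1-p}\qquad\text{on }I.
\end{equation}
Let $\check U\le U$ be the convex envelope of $U$ on $I$. Its second difference vanishes at interior points where $\check U<U$. At an interior point $i$ where $\check U_i=U_i$, it is at most $u_{i+1}-u_i$, and $U$ has a supporting line on $I$ with slope in $[u_i,u_{i+1}]$. Let $k$ be the distance from $i$ to the endpoints of $I$. Proposition \ref{P2} with $\eps=1$, $\kappa=0$ and $h=k$, together with \eqref{Dud}, gives
$$
u_{i+1}-u_i\le C\min\big(k^{-m},\ell(j)^{-m}\big).
$$
The Dirichlet Green's function of the second difference on $I$, with pole $i$, is at most $k$. Hence
$$
U_I-\check U\le C\sum_{k\ge1}k\min\big(k^{-m},\ell(j)^{-m}\big)\le C\ell(j)^{2-m}=C\ell(j)^{1-p},
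$$
which proves \eqref{concave}.

\emph{Step 2: an adapted grid.} Define nodes by $x_0:=0$, $x_{k+1}:=x_k+\lfloor d_k/10\rfloor$ for $k\ge0$ and $x_{k-1}:=x_k-\lfloor d_k/10\rfloor$ for $k\le0$, where $d_k:=d(x_k)$. Both cells adjacent to $x_k$ have length in $[d_k/12,d_k/9]$. Let $\tilde U$ be the piecewise affine interpolant of $U$ at the nodes. Its slope $s_k$ on $[x_k,x_{k+1}]$ is the mean of $u$ over $(x_k,x_{k+1}]$. Set $\sigma_k:=s_k-s_{k-1}$.

Evaluating \eqref{concave} at $x_k$ for $I=[x_{k-1},x_{k+1}]$ gives the one-sided bound
\begin{equation}\label{oleinik}
\sigma_k\le C\eps A\,d_k^{-p}.
\end{equation}
For $i\in[x_k,x_{k+1}]$, we bound $U_i$ from below by using \eqref{concave} on this cell. We bound it from above by evaluating \eqref{concave} at $x_k$ for $I=[x_{k-1},i]$. This gives
\begin{equation}\label{interp}
|U-\tilde U|\le C\eps A\,d_k^{1-p}+d_k|\sigma_k|\qquad\text{on }[x_k,x_{k+1}].
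\end{equation}

\emph{Step 3: small values of $d$ come from large jumps.} Fix $j$, and let $y\in\Z$ minimize $d(y)+|j-y|/10$. With $h:=d(y)$, we have
$$
h+|j-y|/10\le d(j),\qquad d(i)\ge h-|i-y|/10\quad\text{for all }i.
$$
If $2h>H$, then $d(j)^{-m}\le C/n$. Suppose that $2h\le H$. On $[y-3h,y+3h]$ we have $h/2\le d\le4h$. This interval therefore contains a bounded number of nodes, and it contains every cell that meets $[y-2h,y+2h]$. Let $s'$ be the slope of one of the latter cells. The maximality of $d(y)$ and \eqref{interp} give
$$
A(2h)^{1-p}<\operatorname*{osc}_{|i-y|\le2h}(U_i-s'i)\le C\eps Ah^{1-p}+Ch\sum_{|x_k-y|\le3h}|\sigma_k| .
$$
For small $\eps$, there is thus a node $x_k$ such that
\begin{equation}\label{active}
|\sigma_k|\ge cA\,d_k^{-p}
\end{equation}
and $d_k+|j-x_k|\le14\,d(j)$. Call a node \emph{active} if it satisfies \eqref{active}. We have proved that, for every $j$,
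$$
d(j)^{-m}\le\frac Cn+C\sum_{\substack{x_k\text{ active}\\|j-x_k|\le14H}}\big(d_k+|j-x_k|\big)^{-m}.
$$

\emph{Step 4: summation.} We multiply by $\omega_j$ and sum over $j$. Since $R\ge H$,
$$
\Sigma\le C\frac Rn+C\sum_{x_k\text{ active}}\omega_{x_k}d_k^{-p}\le C\frac Rn+\frac CA\sum_k\omega_{x_k}|\sigma_k| .
$$
Write $|\sigma_k|=2(\sigma_k)_+-\sigma_k$. By \eqref{oleinik}, $\sum_k\omega_{x_k}(\sigma_k)_+\le C\eps A\,\Sigma$. Summation by parts gives
$$
-\sum_k\omega_{x_k}\sigma_k=\sum_k(\omega_{x_{k+1}}-\omega_{x_k})(s_k-s)\le\frac CR\sum_j\omega_j|u_j-s| .
$$
Hence $\Sigma\le CR/n+C\eps\Sigma+CR^{-1}\sum_j\omega_j|u_j-s|$. We fix $\eps$ small enough to absorb $C\eps\Sigma$, and conclude with \eqref{Dud}.
\end{proof}

\subsection{The Hopf--Lax formula and the amplitude}

Let $f^*$ be the Legendre transform of $f$. We extend $U^0$ to $\R$ by affine interpolation.

\begin{lemma}\label{L7}
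There is $C_2\ge1+2\sup f''$ such that the following holds for small $\delta$. Let $M>0$ with $|s|+2M\le\delta$, and let $\ell:=M^{-1/p}$. Assume that $|w^n_j|\le M$ whenever $n\le n_0$ and $|j-j_0-\alpha(n-n_0)|\le C_2(Mn_0+\ell)$. Then
$$
\Big|U^{n_0}_{j_0}-\min_{|s'-s|\le2M}\Big\{U^0\big(j_0-n_0f'(s')\big)+n_0f^*\big(f'(s')\big)\Big\}\Big|\le C\ell^{1-p}.
$$
\end{lemma}

\begin{proof}
The scale $\ell$ is large, because $\delta$ is small. For $|s'-s|\le2M$, let $W'$ be the function $W$ associated with the state $s'$. In the region of the statement, $|u-s'|\le3M\le(\ell/2)^{-p}$. The expression in braces minus $U^{n_0}_{j_0}$ equals
\begin{equation}\label{difference}
W'\big(j_0-n_0f'(s'),0\big)-W'(j_0,n_0).
\end{equation}
By Lemma \ref{L6} with $h=\ell/2$, this is at least $-C\ell^{1-p}$ for every $s'$. It remains to find one $s'$ for which it is at most $C\ell^{1-p}$.

Let $N:=n_0+\ell^m$ and $X:=j_0+\alpha\ell^m$. For $n\le n_0$, define $\mathsf s(j,n)$ and $\Psi(j,n)$ by
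$$
f'\big(\mathsf s(j,n)\big)=\frac{X-j}{N-n},\qquad\Psi(j,n):=U^n_j+(N-n)f^*\Big(\frac{X-j}{N-n}\Big).
$$
Taylor's formula for $f^*$ gives, for every $s'$,
\begin{equation}\label{Psi}
0\le\Psi(j,n)-W'(j,n)-s'X+f(s')N\le C\,\frac{\big(X-j-f'(s')(N-n)\big)^2}{N-n}.
\end{equation}
Let $J_n:=\{j:|\mathsf s(j,n)-s|\le C_3M\}$ and $\psi(n):=\min_{J_n}\Psi(\cdot,n)$, where $C_3$ is large. We take $C_2$ so large that the region of the statement contains the sets $J_n\times\{n\}$ and the cylinders of radius $\ell/2$ used below.

The function $\mathsf s(\cdot,n)$ is decreasing, with slope at most $C/(N-n)\le CM/\ell$ in absolute value. Moreover, $\Psi(j+1,n)-\Psi(j,n)=u^n_{j+1}-\mathsf s(\xi,n)$ for some $\xi\in(j,j+1)$. It follows that, at a minimizer $j\in J_n$, the state $s':=\mathsf s(j,n)$ satisfies $|s'-s|\le2M$. For large $C_3$, the set $J_n$ then contains all $i$ with $|i-j|\le(N-n)^{1/m}$.

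Let $n\ge1$ and $h_n:=\min(n,N-n)^{1/m}$. By minimality and \eqref{Psi},
$$
W'(i,n)\ge W'(j,n)-Ch_n^{1-p}\qquad\text{for }|i-j|\le h_n .
$$
Proposition \ref{P2} with $\eps=1$, or the bound $|u-s'|\le(\ell/2)^{-p}$, shows that $|u-s'|\le\ell_n^{-p}$ on the cylinder $\cC_{\ell_n}(j,n)$ of the state $s'$, where $\ell_n:=\max(ch_n,\ell/2)$. Let $n':=\max(0,n-\lfloor\ell_n^m\rfloor)$, and let $j'\in J_{n'}$ be an integer nearest to $j-f'(s')(n-n')$. Lemma \ref{L3}(b) and \eqref{Psi} give
$$
\psi(n')\le\Psi(j',n')\le\psi(n)+C\ell_n^{1-p}.
$$

We iterate from $n=n_0$ down to $0$. For any $\lambda$, the times with $\ell_n\le2\lambda$ lie in two intervals of length $C\lambda^m$. So a bounded number of steps have $\ell_n\in[\lambda,2\lambda]$, and the errors form a geometric series. We obtain
$$
\psi(0)\le\psi(n_0)+C\ell^{1-p}\le\Psi(j_0,n_0)+C\ell^{1-p}.
$$
Let $y$ be a minimizer at time $0$, and $s':=\mathsf s(y,0)$. Since $M^2\ell^m=\ell^{1-p}$, \eqref{Psi} gives $W'(y,0)\le W'(j_0,n_0)+C\ell^{1-p}$. As $|y-j_0+n_0f'(s')|\le CM\ell^m=C\ell$, the quantity \eqref{difference} is at most $C\ell^{1-p}$.
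\end{proof}

We need the bound on the amplitude in a weighted form.

\begin{proposition}\label{P4}
There exist $A\ge1$ and $\eps_1>0$ such that the following holds for small $\delta$. Let $\varpi(x):=\nu+\eta|x-y|$, with $\nu>0$, $0\le\eta\le\nu^{m/p}$ and $\eta T\le\eps_1$. If $|w^0_j|\le\varpi(j)$ for all $j$, then $|w^n_j|\le A\,\varpi(j-\alpha n)$ for all $j$ and all $n\le T$.
\end{proposition}

\begin{proof}
We choose constants in the order $\eps,K,A,\eps_1,\delta$, and $C$ depends on none of them. Assume that the bound holds before time $n_0$. We may assume $\nu\le1$, so that $\eta\le\nu$. By \eqref{onestep}, $|w^n_j|\le C_4A\,\varpi(j-\alpha n)$ for $n\le n_0$, with $C_4\ge1$. Fix $j_0$ and set
$$
\varpi_0:=\varpi(j_0-\alpha n_0),\qquad M:=2C_4A\varpi_0,\qquad\ell:=M^{-1/p}.
$$
We must prove $|w(z_0)|\le A\varpi_0$. We may assume $A\varpi_0\le2\delta$, so that $M\le4C_4\delta$.

Suppose first that $n_0\ge(K\ell)^m$. Where $|j-j_0-\alpha(n-n_0)|\le\varpi_0/\eta$, we have $|w|\le M$ for $n\le n_0$, and $|w|\le M/A$ for $n=0$. This radius, which is infinite if $\eta=0$, satisfies
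$$
\frac{\varpi_0}\eta\ge\max\Big(A^{1/p}\ell,\ \frac{Mn_0}{2C_4A\eps_1}\Big)\ge K\ell+C_2(Mn_0+\ell)
$$
for large $A$ and small $\eps_1$. So Lemma \ref{L7}, with $\delta$ replaced by $9C_4\delta$, applies at every $(j,n_0)$ with $|j-j_0|\le K\ell$. The minimum in that lemma, minus $sj$, is $(M/A)$-Lipschitz in $j$. Hence the oscillation of $W^{n_0}$ over $|j-j_0|\le K\ell$ is at most $(C+2K/A)\ell^{1-p}\le C\ell^{1-p}$. Proposition \ref{P2} gives
$$
|w(z_0)|^{1-1/p}\le\big(C\eps+K_\eps K^{1-p}\big)M^{1-1/p}.
$$
We fix $\eps$ and $K$ so that this implies $|w(z_0)|\le M/(2C_4)=A\varpi_0$.

Suppose now that $n_0\le(K\ell)^m$. By \eqref{eqW} and \eqref{Q}, Lemma \ref{L2} applies to $w$ up to time $n_0$ with $b=CA\varpi$, provided that $CA\eps_1\le\eps_0$. Since $n_0M^{m/p}\le K^m$ and $\eta\,n_0^{1/m}\le\eta^{p/m}\le\nu$, it gives
$$
|w(z_0)|\le C\e^{CK^m}\big(\varpi_0+\eta\,n_0^{1/m}\big)\le C\e^{CK^m}\varpi_0 .
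$$
This is at most $A\varpi_0$ for large $A$.
\end{proof}

\subsection{End of the proof}\label{end}

\paragraph{The amplitude.} Fix $\delta_1$ such that all the above results hold under \eqref{apriori} with $\delta=\delta_1$. As long as \eqref{apriori} holds, Proposition \ref{P4} with $s=0$ and $\eta=0$ gives $\|u^T\|_{\ell^\infty}\le A\|u^0\|_{\ell^\infty}$. By \eqref{onestep}, $\|u^{T+1}\|_{\ell^\infty}\le CA\|u^0\|_{\ell^\infty}$. So if $\|u^0\|_{\ell^\infty}\le\delta_1/(CA)$, the solution is global and \eqref{apriori} holds for every $T$. Proposition \ref{P4} now gives \eqref{mainsup} for $s=u^0_0$, and the triangle inequality gives it for every $s$.

\paragraph{The smoothing effect.} Let $H:=n^{1/m}$, $s:=u^0_0$ and $M:=A\osc u^0$, so that $|w|\le M$ everywhere. If $M\le H^{-p}$, Lemma \ref{L3}(a) gives $|Du^n|\le C/n$. Otherwise $H/n\le M$, and we apply Proposition \ref{P3} with $x_*\in I$ and $R=\max(|I|,H)$. In both cases \eqref{mainloc} follows.

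\paragraph{The total variation.} Let $\TV(u^0)<\infty$ and $T\ge1$. Set $H:=T^{1/m}$ and $\eta:=\eps_2/T$, where $\eps_2$ is a small constant. Call $y\in\Z$ \emph{good} if
$$
|u^0_j-u^0_y|\le\eta\,|j-y|\qquad\text{for all }j\in\Z,
$$
and \emph{bad} otherwise. A bad point is an endpoint of an interval on which the variation of $u^0$ exceeds $\eta$ times the length. Any finite family of intervals has a subfamily with the same union that covers no point more than twice. Hence
\begin{equation}\label{bad}
\#\{\text{bad points}\}\le4\TV(u^0)/\eta .
\end{equation}

Let $y$ be good, $s:=u^0_y$ and $X(y):=y+Tf'(u^0_y)$. Proposition \ref{P4} with $\nu=H^{-p}$ gives
\begin{equation}\label{cone}
|w^n_j|\le A\big(H^{-p}+\eta\,|j-y-\alpha n|\big),\qquad n\le T .
\end{equation}
The sequence $v:=Du$ satisfies $v^{n+1}=\ba\star v^n-D(DQ^n)$. By \eqref{Q} and \eqref{cone}, Lemma \ref{L2} applies with $b(x)=C(H^{-p}+\eta|x-y|)$ if $\eps_2$ is small. Since $Tb(x)^{m/p}\le C$ for $|x-y|\le8H$, we get
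\begin{equation}\label{short}
\sum_{|j-X(y)|\le8H}|Du^T_j|\le C\sum_i\e^{-c|i-y|/H}\,|Du^0_i| .
\end{equation}
On the other hand, \eqref{cone} and Proposition \ref{P3} give, for every $R\ge H$,
\begin{equation}\label{long}
\sum_{|j-X(y)|\le R}|Du^T_j|\le C\,\frac RT .
\end{equation}

Let $(y_k)_{k\in\Z}$ be a maximal family of good points at mutual distance at least $H$, in increasing order, and let $g_k:=y_{k+1}-y_k$. For small $\eps_2$, we have $|X(y_{k+1})-X(y_k)|\le2g_k$. Since $X(y_k)\to\pm\infty$ as $k\to\pm\infty$, the intervals $I_k:=\{j:|j-X(y_k)|\le2g_k\}$ cover $\Z$.

For the indices with $g_k\le4H$, we use \eqref{short}. As the $y_k$ are $H$-separated, these intervals contribute at most $C\TV(u^0)$ to $\TV(u^T)$. If $g_k>4H$, all integers in $[y_k+H,y_{k+1}-H]$ are bad by maximality, and there are at least $g_k/4$ of them. By \eqref{long} and \eqref{bad}, the corresponding intervals contribute at most
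$$
\frac CT\sum_{g_k>4H}g_k\le\frac C{\eta T}\TV(u^0)=\frac C{\eps_2}\TV(u^0).
$$
This proves \eqref{mainTV} and ends the proof of Theorem \ref{thm}.

\section{Consequences and examples}\label{sec4}

\subsection{The characterization of stable schemes}

We prove Corollary \ref{cor1}. If $p$ is odd, then
$$
\e^{-\ii f'(s)\xi}F_s(\e^{\ii\xi})=1-\beta(s)\,\xi^{p+1}+O(\xi^{p+2})
$$
uniformly for $s$ near $\bar u$, where $\beta$ is real and continuous. We have $\beta(\bar u)\ne0$ by optimality of the exponent, and then $\beta(\bar u)>0$ since $|F_{\bar u}|\le1$ on the unit circle. By compactness away from $\xi=0$, Assumption \ref{A2} holds after adjusting $\delta_0$, $c_0$ and $C_0$. So (i) implies (iii) by Theorem \ref{thm}. Clearly (iii) implies (iv).

By Thom\'ee's theorem \cite{Thomee}, in the present setting (ii) holds if and only if $F_{\bar u}(\e^{\ii\xi})=\exp(\ii\alpha\xi-\beta\xi^{2\mu}(1+o(1)))$ with $\alpha$ real, $\mu$ a positive integer and ${\rm Re}\,\beta>0$. So (ii) implies (i).

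It remains to show that (iv) implies (ii). Suppose that $\|\ba_{\bar u}^{\star n_k}\|_{\ell^1}\ge4^k$ for all $k\ge1$, and let $\delta\in(0,\delta_0]$. The $n_k$-th iterate of the scheme is differentiable at $\bar u$. So there is $\eps_k\in(0,2^{-k}\delta]$ such that a jump from $\bar u$ to $\bar u+\eps_k$ has variation at least $4^k\eps_k/2$ after $n_k$ steps. Place $\lceil2^{-k}/\eps_k\rceil$ rectangular pulses of height $\eps_k$ in $[2k,2k+1]$. We choose a mesh size $\Delta x_k$ so small that their jumps can be put at grid points, at least $2rn_k+2$ cells away from each other and from the ends of the interval. Adding all these pulses to $\bar u$ defines $u_0\in BV(\R)$ with $\|u_0-\bar u\|_{L^\infty}\le\delta$. On the mesh $\Delta x_k$, we have $n_k\Delta x_k\le1$, and the jumps in $[2k,2k+1]$ do not interact during $n_k$ steps. Hence $\TV(u^{n_k})\ge2^{k-1}$ if $u^{n_k}$ exists, and (iv) fails.

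\subsection{Convergence and large time asymptotics}

For the linear scheme, the attractor of \cite{RSC,CF2} is an oscillating kernel of width $n^{1/(p+1)}$. For the nonlinear scheme, it is replaced by Lax's $N$-wave \cite{Lax}.

\begin{corollary}\label{cor2}
In the setting of Theorem \ref{thm}, and after decreasing $\delta$, the following hold.
\begin{enumerate}
\item[(a)] Let $\|u_0-\bar u\|_{L^\infty(\R)}\le\delta$. As $\Delta x\to0$, the piecewise constant solutions starting from the cell averages of $u_0$ converge in $L^1_{\rm loc}(\R)$, at every positive time, to the entropy solution of \eqref{CL}.
\item[(b)] Let $u^0-\bar u\in\ell^1$ and $\gamma:=f''(\bar u)$. There exist $x_1\le0\le x_2$, with $x_2^2-x_1^2=2\gamma\sum_j(u^0_j-\bar u)$, such that
$$
\sqrt n\,\big(u^n_{\lfloor f'(\bar u)n+x\sqrt n\rfloor}-\bar u\big)\longrightarrow\frac x\gamma\,\mathbf 1_{[x_1,x_2]}(x)\qquad\text{in }L^1_{\rm loc}(\R).
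$$
\end{enumerate}
\end{corollary}

\begin{proof}
We normalize $\bar u=s=0$ and $\gamma>0$. Lemma \ref{L7} applies at every point with $M=A\|u^0\|_{\ell^\infty}$. Since $|u^0|\le M$, the minimum in that lemma is also the minimum over all $s'\in\R$. This is the Hopf--Lax formula for the primitive of the entropy solution \cite{Lax}. In physical units, the numerical and exact primitives thus differ by $O(\Delta x)$, uniformly in space and time. By \eqref{mainloc} and Helly's theorem, (a) follows.

For (b), $W^0$ is bounded and has limits $W_\pm$ at $\pm\infty$, which the scheme preserves. The formula reads
\begin{equation}\label{HL}
W^n_j=\min_y\Big\{W^0(y)+n\,L\Big(\frac{j-\alpha n-y}n\Big)\Big\}+O(M^{1-1/p}),
\end{equation}
where $L(\lambda):=f^*(\alpha+\lambda)+f(0)$ satisfies $L(\lambda)\ge c\lambda^2$, and $L(\lambda)\sim\lambda^2/(2\gamma)$ as $\lambda\to0$. In particular, $W$ is bounded. Constants now depend on this bound.

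We use Proposition \ref{P3} with $R=\sqrt n$, together with the inequality $|w^n_j|\le\sum_{|i-j|\le k}|Dw^n_i|+C/k$ for $k=\lfloor\theta R\rfloor$. For a small fixed $\theta$ and large $n$, the term in $Dw$ is absorbed, and we get
$$
\|w^n\|_{\ell^\infty}+\sup_{x_*}\sum_{|j-x_*|\le\sqrt n}|Dw^n_j|\le C/\sqrt n .
$$
We may therefore restart \eqref{HL} at a large time $n_1$, with $M=C/\sqrt{n_1}$. For $\pm x>0$, every limit point of $W^n_{\lfloor\alpha n+x\sqrt n\rfloor}$ is then within $CM^{1-1/p}$ of $\min(W_\pm,\inf W^{n_1}+x^2/(2\gamma))$. Let $n_1\to\infty$ along a subsequence for which $\inf W^{n_1}$ has a limit $W_*\le W_\pm$. The rescaled primitives are seen to converge to $\min(W_\pm,W_*+x^2/(2\gamma))$. Their derivatives converge in $L^1_{\rm loc}$ by Helly's theorem, which gives (b).
\end{proof}

\subsection{A third order scheme}

The $O3$ scheme for the transport equation, with Courant number $\lambda$, has the coefficients
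\begin{align*}
a_{-1}(\lambda)&=-\frac{\lambda(1-\lambda)(2-\lambda)}6,&a_0(\lambda)&=\frac{(2-\lambda)(1-\lambda^2)}2,\\
a_1(\lambda)&=\frac{\lambda(2-\lambda)(1+\lambda)}2,&a_2(\lambda)&=-\frac{\lambda(1-\lambda^2)}6 .
\end{align*}
By the explicit formulas in \cite[Section 4]{CF2}, it satisfies the inequalities of Assumption \ref{A2} with $p=3$, locally uniformly for $\lambda\in(0,1)$. Let $f$ be of class $C^2$, with $0<f'(\bar u)<1$ and $f''(\bar u)\ne0$. The scheme
$$
u^{n+1}_j=\bar u+\sum_{i=-1}^2\int_{\bar u}^{u^n_{j-i}}a_i\big(f'(s)\big)\,{\rm d}s
$$
is conservative and consistent with \eqref{CL}, because $\sum_ia_i(\lambda)=1$ and $\sum_ii\,a_i(\lambda)=\lambda$. Its numerical flux is $C^2$, and its linearizations are $O3$ schemes. So Theorem \ref{thm} applies. It still applies after adding to the flux any smooth term that is quadratic in the differences of $u$, since this leaves the linearizations unchanged.

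\subsection{Large data under a CFL condition}

Let $g\in C^2(\R)$ satisfy $0<\inf g''\le\sup g''<\infty$, and let $p=2\mu-1\ge3$. Let $\mathcal D$ be a centered difference that approximates $\Delta x\,\partial_x$ with order $p+1$. Let $\mathcal{R}(u)$ be one step of an explicit Runge--Kutta method of order at least $p$ for $\dot u=-\mathcal Dg(u)/\Delta x$. With $\lambda:=\Delta t/\Delta x$ and $(\mathcal Lu)_j:=2u_j-u_{j+1}-u_{j-1}$, consider the scheme with Kreiss--Oliger dissipation
\begin{equation}\label{KO}
u^{n+1}=\mathcal R(u^n)-\beta\,\mathcal L^\mu u^n,\qquad0<\beta<2^{-p}.
\end{equation}

\begin{corollary}\label{cor3}
There exist $\nu_0>0$ and $C>0$, independent of $\lambda$ and of the data, such that every solution to \eqref{KO} with $\lambda\,\|g'(u^0)\|_{\ell^\infty}\le\nu_0$ satisfies \eqref{mainTV} and \eqref{mainsup}. It also satisfies \eqref{mainloc} with $\lambda n$ in place of $n$ on the right hand side.
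\end{corollary}

\begin{proof}
Let $g'(u_*)=0$. The unknown $\lambda(u-u_*)$ solves the same scheme with mesh ratio $1$ and flux $f(s):=\lambda^2\big(g(u_*+s/\lambda)-g(u_*)\big)$. We have $f(0)=f'(0)=0$, and $f''$ has the same bounds as $g''$. So Assumption \ref{A1} holds at $\bar u=0$, uniformly in $\lambda$. The symbol is
$$
F_s(\e^{\ii\xi})=P\big(\ii f'(s)\,d(\xi)\big)-\beta\,\big(2\sin(\xi/2)\big)^{p+1},
$$
where $d(\xi)=\xi+O(\xi^{p+2})$ is real and $P(\ii y)=\e^{\ii y}+O(y^{p+1})$ is the stability polynomial. Since $2^{p+1}\beta<2$, we get $|F_s(\e^{\ii\xi})|\le1-c\,\xi^{p+1}+C(s\xi)^{p+1}$ for small $s$. Thus Assumption \ref{A2} holds uniformly in $\lambda$ as well. Finally, $\lambda|u^0-u_*|\le\nu_0/\inf g''$, so Theorem \ref{thm} applies for small $\nu_0$.
\end{proof}

\end{document}
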